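\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\del}{\partial}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\abs}[1]{\lvert#1\rvert}

\begin{document}

\title{Contact structures on random $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a random closed $3$-manifold, given by a Heegaard
splitting of any fixed genus $g\geq 2$, carries a smooth taut foliation
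with probability tending to one. It therefore has a universally tight
contact structure for each of its orientations.

This follows from a uniform result about Dehn surgery on three curves
that bound a pair of pants.

The proof rests on the fact that a pair of pants can be made to touch a
taut foliation at a single point.
\end{abstract}

\maketitle

A co-oriented foliation of a closed oriented $3$-manifold $M$ by
surfaces is \emph{taut} if every leaf is crossed by a closed
transversal. A contact structure on $M$ is \emph{universally tight} if
its lift to the universal cover has no overtwisted disc. Eliashberg and
Thurston~\cite{ET} showed that a smooth structure of the first kind
gives rise to structures of the second kind, one for each orientation
of $M$.

Which manifolds carry such structures is a basic question of the
subject. Gabai~\cite{Gab} constructed taut foliations on all
irreducible manifolds with positive first Betti number.
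Colin~\cite{Co} and Honda, Kazez and Mati\'c~\cite{HKM} constructed
universally tight contact structures on all irreducible toroidal
manifolds. For elliptic manifolds Gadgil~\cite{Gad} found exactly which
orientations admit a universally tight structure; in the tetrahedral,
octahedral and icosahedral cases only one of the two does. The Seifert
fibred spaces with no tight structure at all, the first of which is due
to Etnyre and Honda~\cite{EH}, were determined by Lisca and
Stipsicz~\cite{LS}.

Much less is understood about hyperbolic rational homology spheres.
Some of them have no taut foliation~\cite{RSS}, and whether they all
have a tight contact structure is a long-standing question
(see~\cite{Ho}). There are existence theorems for many families of Dehn
fillings, among them those of Roberts~\cite{Ro}, Li and
Roberts~\cite{LR} and Kalelkar and Roberts~\cite{KR}. These either
assume that the manifold being filled is fibred, or give a range of
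slopes that depends on it in an uncontrolled way.

However, almost all $3$-manifolds are hyperbolic rational homology
spheres, in the following sense due to Dunfield and Thurston~\cite{DT}.
Let $H$ and $H'$ be handlebodies of genus $g\geq 2$, with boundaries
identified with a surface $\Sigma$. For $w$ in the mapping class group
$\Mod(\Sigma)$, let $M(w)$ be obtained by gluing $x\in\del H$ to
$w(x)\in\del H'$. Let $\rho$ be a probability measure on $\Mod(\Sigma)$
whose support is finite and generates $\Mod(\Sigma)$ as a semigroup,
and let $w_n$ be the product of $n$ independent elements with law
$\rho$. Then $M(w_n)$ is a rational homology sphere~\cite{DT} and is
hyperbolic~\cite{Ma} with probability tending to $1$. Our aim is to
settle the existence question for these manifolds.

\begin{theorem}\label{T:main}
For every $g\geq 2$ and every $\rho$ as above, the probability that
$M(w_n)$ has a smooth taut foliation tends to $1$ as $n\to\infty$.
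\end{theorem}

The consequence for contact geometry is the following.

\begin{theorem}\label{T:contact}
With probability tending to $1$, the manifold $M(w_n)$ has a
universally tight, weakly fillable positive contact structure for each
of its two orientations.
\end{theorem}

Thus the obstructions met on elliptic manifolds are absent from a
typical $3$-manifold.

\begin{remark}
By~\cite{OS}, it also follows that a random $3$-manifold is not a
Heegaard Floer L-space. So the conjectured equivalence between having a
taut foliation and not being an L-space holds generically
(see~\cite{Du} for this conjecture and for experimental data). We do
not prove that the fundamental group is generically left-orderable, nor
that every hyperbolic manifold has a tight contact structure.
\end{remark}

We deduce these results from a statement that involves no randomness.
Let $P$ be an oriented pair of pants embedded in an oriented rational
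homology sphere $M$, with boundary curves $\gamma_1,\gamma_2,\gamma_3$.
Let $\mu_i$ be the positive meridian of $\gamma_i$ and $\lambda_i$ the
longitude determined by $P$. For $N\in\Z$, let $M_N$ be the result of
Dehn surgery along the slopes
$$\mu_1-2N\lambda_1,\qquad \mu_2-2N\lambda_2,\qquad \mu_3+N\lambda_3.$$
Let $l$ be the matrix of rational linking numbers
$l_{ij}=\lk(\lambda_i,\gamma_j)$. If $l$ has rank two, there is a
unique $b\in\Q^3$ with $b_1+b_2+b_3=0$ and $lb=(1,1,-2)$, and we put
$\beta=\max\abs{b_i}$.

\begin{theorem}\label{T:pants}
There is a universal constant $C$ with the following property. Suppose
that the exterior of $\del P$ is irreducible and that $l$ has rank two.
If neither $M_N$ nor $M_{N'}$ has a smooth taut foliation, then
$\abs{N-N'}<C(1+\beta)$.
\end{theorem}

The point is that the bound depends only on linking numbers, however
complicated the link exterior may be. To prove it we start with one of
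Gabai's foliations of the exterior and isotope $P$ so that it has a
single tangency. Depending on the sign of that tangency, the foliation
can be wound further around $P$ in one direction or the other. The
winding leaves room to correct the holonomy on the three boundary tori
independently.

The operations we perform on foliations are of a familiar kind. Cutting
along a vertical rectangle and regluing is used in~\cite{Gab2}
and~\cite{Ro}, and adjusting boundary holonomy by commutators is the
method of~\cite{EHN} for Seifert fibred spaces. What we add is the use
of a single tangency to make the result uniform.

\section{Preliminaries}

We collect the definitions and the known theorems that are used below.
All $3$-manifolds are compact and oriented. All foliations are of class
$C^\infty$, have codimension one, are co-oriented, and are transverse
to the boundary. Tautness is defined in the same way whether or not
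there is a boundary. We shall use the standard fact that a non-compact
leaf always meets a closed transversal.

\begin{definition}
A contact structure, given locally as $\ker\alpha$, is \emph{positive}
if $\alpha\wedge d\alpha>0$. It is \emph{overtwisted} if some embedded
disc is tangent to it all along the boundary of the disc, and
\emph{tight} if there is no such disc.
\end{definition}

\begin{theorem}[Eliashberg--Thurston~\cite{ET}]\label{T:ET}
If a closed manifold other than $S^1\times S^2$ has a taut foliation,
then for each orientation it has a positive contact structure that is
universally tight and weakly semi-fillable.
\end{theorem}

Weakly semi-fillable contact structures are weakly fillable
by~\cite{El} and~\cite{Et}.

\begin{theorem}[{Gabai~\cite[Theorem 5.5]{Gab}}]\label{T:Gabai}
Let $X$ be irreducible, with boundary a union of tori. Let $S$ be an
incompressible surface of minimal Thurston norm in a non-zero class of
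$H_2(X,\del X)$. Suppose that $S$ has no closed components and that its
boundary curves on each torus are essential and coherently oriented.
Then $S$ is a union of leaves of a taut foliation whose restriction to
each boundary torus is the suspension of a diffeomorphism of the
circle.
\end{theorem}

Gabai's foliation can fail to be smooth only along torus components of
$S$, which we have excluded.

\begin{theorem}[Roussarie~\cite{Rou}, Thurston~\cite{Th}]\label{T:RT}
Let $\F$ be a foliation as in Theorem~\ref{T:Gabai}. Let $P$ be a
properly embedded, connected, oriented, $\pi_1$-injective surface with
$\chi(P)<0$, whose boundary is non-empty and transverse to $\F$. Then
$P$ can be isotoped, keeping its boundary transverse to $\F$, so that
all its tangencies with $\F$ are non-degenerate saddles.
\end{theorem}

An account of this theorem is in~\cite[Section 9.5]{CC}. We also need
the following fact about diffeomorphisms.

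\begin{theorem}[\cite{BIP}, \cite{Ts}]\label{T:comm}
Every compactly supported diffeomorphism of an open interval is a
product of two commutators of such diffeomorphisms.
\end{theorem}

The last two results concern random walks.

\begin{theorem}[Maher~\cite{Ma}]\label{T:Maher}
With probability tending to $1$, the manifold $M(w_n)$ is hyperbolic,
and in particular irreducible.
\end{theorem}

Let $\Lag$ be the variety of Lagrangian subspaces of $H_1(\Sigma;\R)$.
The group $\Mod(\Sigma)$ acts on it through $Sp(2g,\Z)$, which is
Zariski dense in $Sp(2g,\R)$. Hence the theory of random matrix
products gives the following (see~\cite{GR}, \cite{GM}
and~\cite[Chapters 4 and 10]{BQ}).

\begin{theorem}\label{T:matrices}
There is a probability measure $\nu$ on $\Lag$ such that, for every
$\Lambda\in\Lag$, the law of $w_n\Lambda$ converges weakly to $\nu$.
Every proper algebraic subvariety of $\Lag$ has $\nu$-measure zero.
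\end{theorem}

The same holds for $w_n^{-1}$, which is again such a random walk. We
denote its limit measure by $\check\nu$.

\section{Pairs of pants}

Let $M$ and $P$ be as in the introduction, and let $X$ be the exterior
of $\del P$, with boundary tori $T_1,T_2,T_3$. We regard $P$ as
properly embedded in $X$, with boundary
$\lambda_1\cup\lambda_2\cup\lambda_3$. Throughout we write
$$(a_1,a_2,a_3)=(1,1,-2),$$
so that $M_N$ is the filling of $X$ along the slopes
$\mu_i-(2N/a_i)\lambda_i$.

\subsection{Cohomology of the exterior}

The meridians form a basis of $H_1(X;\Q)$, and
$[\lambda_i]=\sum_j l_{ij}[\mu_j]$. The matrix $l$ is symmetric. Its
columns, and hence its rows, sum to zero because $\sum[\lambda_i]=0$.
If $l$ has rank two, it therefore restricts to an automorphism of the
plane $x_1+x_2+x_3=0$, and so $b$ is well defined.

For each integer $n$ we define $u_n\in H^1(X;\Q)$ by its values on the
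meridians. Since $l$ annihilates $(1,1,1)$, we have
\begin{equation}\label{E:classes}
u_n(\mu_i)=b_i+n,\qquad u_n(\lambda_i)=a_i.
\end{equation}
Note also that every closed oriented surface in $X$ separates $M$, and
so is zero in $H_2(X,\del X)$.

\subsection{Irreducibility}

\begin{lemma}\label{L:irred}
If $M$ is irreducible and no $l_{ii}$ is an integer, then $X$ is
irreducible. If $X$ is irreducible, then $P$ is $\pi_1$-injective in
$X$.
\end{lemma}
\begin{proof}
A sphere in $X$ bounds a ball in $M$. If this ball contained
$\gamma_i$, then $\gamma_i$ would be null-homologous and $l_{ii}$ would
be an integer. So the ball lies in $X$.

If $P$ is not $\pi_1$-injective, it is compressible by the loop
theorem. Every essential simple closed curve in $P$ is parallel to some
$\lambda_i$, so $T_i$ is compressible. If $X$ were irreducible it would
then be a solid torus, which it is not.
\end{proof}

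\subsection{Pants in a Heegaard surface}\label{S:Heegaard}

Fix a pair of pants $P\subset\Sigma$ such that $[\gamma_1]$ and
$[\gamma_2]$ are linearly independent in $H_1(\Sigma)$. This is
possible as $g\geq 2$. Let $\tau_i$ be the Dehn twist about $\gamma_i$,
and put $\tau=\tau_1^2\tau_2^2\tau_3^{-1}$.

Let $\Lambda$ and $\Lambda'$ be the kernels of the maps from
$H_1(\Sigma;\R)$ to $H_1(H;\R)$ and $H_1(H';\R)$. For
$\phi,\psi\in\Mod(\Sigma)$, identify the Heegaard surface of
$M(\phi\psi)$ with $\Sigma$ by applying $\psi$ to $\del H$. The kernels
of the two handlebodies become
$$L=\psi\Lambda,\qquad L'=\phi^{-1}\Lambda',$$
and $P$ becomes a pair of pants in $M(\phi\psi)$. Surgery along
$\mu_i-k\lambda_i$ inserts the $k$th power of a Dehn twist into the
gluing map. So, with the appropriate convention for the handedness of
the twists,
\begin{equation}\label{E:twist}
M(\phi\tau^N\psi)=M(\phi\psi)_N.
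\end{equation}

\begin{lemma}\label{L:generic}
The manifold $M(\phi\psi)$ is a rational homology sphere exactly when
$L$ and $L'$ are transverse. The matrix $l$ is then the value at
$(L,L')$ of a fixed rational function on $\Lag\times\Lag$, which is
regular on transverse pairs. Outside a countable union of proper
subvarieties, the pair is transverse, this matrix has rank two, and
none of its diagonal entries is an integer.
\end{lemma}
\begin{proof}
The first claim holds because the real first homology is
$H_1(\Sigma;\R)/(L+L')$. For a transverse pair, write
$[\gamma_i]=y_i+y_i'$ with $y_i\in L$ and $y_i'\in L'$. The longitude
$\lambda_i$ is isotopic in $X$ to the push-off of $\gamma_i$ into $H$.
This push-off bounds a rational chain that crosses $\Sigma$ along a
cycle representing $y_i'$. Hence $l_{ij}=\pm\,y_i'\cdot[\gamma_j]$,
with a fixed sign. This is the required function.

Choose a symplectic basis $e_k,f_k$ with $e_1=[\gamma_1]$ and
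$e_2=[\gamma_2]$. Let $L'$ be spanned by the $f_k$, and $L$ by the
vectors $e_k+\sum_m B_{km}f_m$, where $B$ is symmetric. Then
$l_{ij}=\pm B_{ij}$ for $i,j\leq 2$, and $l_{33}=l_{11}+2l_{12}+l_{22}$.
So $l_{11}l_{22}-l_{12}^2$ is not identically zero and no $l_{ii}$ is
constant. The last claim follows.
\end{proof}

\section{Foliations of a thickened pair of pants}

In this section we construct the pieces that will be inserted into a
foliation of $X$.

\begin{definition}
A closed $1$-form $\eta$ on $P$ is \emph{standard} if the following
hold.
\begin{enumerate}
\item The restriction of $\eta$ to $\lambda_i$ is nowhere zero and has
integral $a_i$.
\item Every point of $P$ is joined to $\del P$ by a path along which
$\eta$ vanishes.
\item For $j=1,2$, some non-singular leaf $\alpha_j$ of $\ker\eta$ is
an arc from $\lambda_j$ to $\lambda_3$.
\end{enumerate}
\end{definition}

Fix a standard form $\eta$. On the universal cover of $\lambda_i$ take
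a coordinate $s$ with $ds=\eta$. We choose the three origins so that
both ends of $\alpha_1$ lie at $s=0$ and both ends of $\alpha_2$ lie at
the same value $s=c$, modulo the periods.

Let $G_i$ be the group of increasing diffeomorphisms of $\R$ that
commute with translation by $a_i$. The \emph{displacement} of
$f\in G_i$ is $\sup\abs{f(s)-s}$. Suppose $k$ is a diffeomorphism of
$\R$ with compact support in an open interval of length less than $1$.
We call $k$ \emph{small}, and write $k^{(i)}\in G_i$ for the element
that agrees with $k$ on this interval and is supported in its
translates by $a_i\Z$.

Let $\F_0$ be the foliation $\ker(dt+\eta)$ of $P\times[0,\ell]$. On
the universal cover of the annulus $\lambda_i\times[0,\ell]$, its
leaves are the level sets of
$$v=s+t.$$

\begin{definition}
A foliation of $P\times[0,\ell]$ is \emph{admissible} if it agrees with
$\F_0$ near $P\times\{0,\ell\}$, it is transverse to
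$\del P\times[0,\ell]$, each of its leaves meets
$\del P\times[0,\ell]$, and it foliates each annulus
$\lambda_i\times[0,\ell]$ by arcs from the bottom to the top. Its
\emph{transition} is the triple
$(\Phi_1,\Phi_2,\Phi_3)\in G_1\times G_2\times G_3$, where $\Phi_i$
sends the value of $v$ at the bottom of a lifted arc to its value at
the top.
\end{definition}

Thus $\F_0$ has transition $(1,1,1)$.

\begin{lemma}\label{L:shear}
Let $k$ be small and let $r$ be an integer with $0\leq 4r\leq\ell-4$.
By changing $\F_0$ only in $P\times(4r,4r+4)$, one can obtain an
admissible foliation with transition $(k^{(1)},1,k^{(3)})$, and also
one with transition $(1,k^{(2)},k^{(3)})$.
\end{lemma}
\begin{proof}
Take a thin neighbourhood $\alpha_1\times[-\delta,\delta]$ of
$\alpha_1$, with $\delta<\frac12$, whose second coordinate $\sigma$
satisfies $d\sigma=\eta$. Conjugating $k$ by an even translation does
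not change any $k^{(i)}$. So we may assume that $k$ is supported in an
interval $I\subset(4r+\frac12,4r+\frac72)$ of length less than $1$.

Choose a smooth family $k_\sigma$ of diffeomorphisms supported in $I$,
equal to $k$ for $\sigma$ near $\delta$ and to the identity for
$\sigma$ near $-\delta$. On
$\alpha_1\times[-\delta,\delta]\times[0,\ell]$, replace $\F_0$ by the
level sets of $k_\sigma(t+\sigma)$. This function has positive
derivative in $t$. Its level sets agree with $\F_0$ near
$\sigma=\pm\delta$ and wherever $t+\sigma\notin I$. Paths in
$P\times\{t\}$ along which $\eta$ vanishes still lie in leaves, so
every leaf meets $\del P\times[0,\ell]$.

Follow a leaf upwards on the universal cover of
$\lambda_i\times[0,\ell]$, where $i$ is $1$ or $3$. The coordinate $s$
decreases, so the leaf crosses each lifted strip from $\sigma=\delta$
to $\sigma=-\delta$. In doing so it replaces $t+\sigma$ by
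$k(t+\sigma)$. On the strip centred at $s=ma_i$ we have
$t+\sigma=v-ma_i$, and this lies in $I$ for at most one $m$. So the
total effect on $v$ is $k^{(i)}$. The annulus over $\lambda_2$ is
untouched.

For the second triple, use $\alpha_2$ in place of $\alpha_1$ and
$t+\sigma+c$ in place of $t+\sigma$, and translate $I$ accordingly.
\end{proof}

We call the triples in Lemma~\ref{L:shear} \emph{moves}. By using a
different $r$ for each factor, any product of at most $\ell/4$ moves is
the transition of an admissible foliation.

\begin{lemma}\label{L:fragment}
If $f\in G_i$ has displacement at most $D$, where $D\geq 1$, then $f$
is a product of at most $100D$ elements $k^{(i)}$ with $k$ small.
\end{lemma}
\begin{proof}
Choose an integer $m$ with $10D<m\leq 12D$, and let $f_j\in G_i$ be
given by $f_j(s)=s+\frac{j}{m}(f(s)-s)$. Then $f$ is the product of the
$m$ elements $h=f_{j+1}f_j^{-1}$, each of displacement less than
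$\frac1{10}$. It is enough to write each $h$ as a product of $8$
factors.

For each of the at most four points $p$ of $\frac12\Z/a_i\Z$, choose
$k_p$ supported in $(p-\frac15,p+\frac15)$ and equal to $h$ near $p$.
Then $\bigl(\prod k_p^{(i)}\bigr)^{-1}h$ is the identity near
$\frac12\Z$. So it is a product of at most four further factors, one
for each complementary interval.
\end{proof}

\begin{proposition}\label{P:block}
There is a universal constant $C_0$ with the following property. If
$D\geq 1$ and $\ell\geq C_0D$, then every triple in
$G_1\times G_2\times G_3$ whose entries have displacement at most $D$
is the transition of an admissible foliation of $P\times[0,\ell]$.
\end{proposition}
\begin{proof}
Let $(\Phi_1,\Phi_2,\Phi_3)$ be the triple. By Lemma~\ref{L:fragment},
some product of at most $200D$ moves has the form
$(\Phi_1,\Phi_2,\Psi)$. Each move has displacement less than $1$ in
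every entry, so $\Psi^{-1}\Phi_3$ has displacement at most $201D$. It
remains to write $(1,1,\Psi^{-1}\Phi_3)$ as a product of moves.

If $k$ and $h$ are supported in the same interval of length less than
$1$, then the commutator of the moves $(k^{(1)},1,k^{(3)})$ and
$(1,h^{(2)},h^{(3)})$ is
$$(1,1,[k,h]^{(3)}).$$
By Theorem~\ref{T:comm}, $(1,1,k^{(3)})$ is therefore a product of $8$
moves for every small $k$. Now apply Lemma~\ref{L:fragment} to
$\Psi^{-1}\Phi_3$. The total number of moves used is at most a
universal multiple of $D$.
\end{proof}

\section{The sign of the saddle}

From now until the end of the proof of Theorem~\ref{T:pants}, we assume
that $X$ is irreducible and that $l$ has rank two. We show that a
foliation of $X$ associated to $u_n$ looks like $\F_0$ near $P$.

\begin{proposition}\label{P:saddle}
For every integer $n$ there is a taut foliation $\F$ of $X$ such that,
after an isotopy of $P$, the following hold.
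\begin{enumerate}
\item There is a collar $P\times[-\delta,\delta]$ of $P$ in which
$\F=\ker(dt+\eta)$,with $\eta$ standard.
\item Each torus $T_i$ contains a closed leaf on whose homology class
$u_n$ vanishes.
\item Every leaf of $\F|_{T_i}$ crosses $\lambda_i$ and returns to it.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a norm-minimising incompressible surface $S$ dual to a positive
multiple of $u_n$. Its closed components are zero in $H_2(X,\del X)$,
so we discard them. As usual we may take its boundary to be essential
and coherently oriented on each torus. Let $\F$ be given by
Theorem~\ref{T:Gabai}. Since $u_n(\lambda_i)\neq 0$, the surface $S$
meets every $T_i$, which gives (2).

The foliation of $T_i$ is a suspension, and its closed leaves have
non-zero intersection number with $\lambda_i$. So we can isotope $P$ to
make each $\lambda_i$ a transversal, positive for $i=1,2$ and negative
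for $i=3$. Every leaf in $T_i$ is closed or spirals towards closed
leaves, and this gives (3).

By Lemma~\ref{L:irred} and Theorem~\ref{T:RT}, we may assume that $P$
has only saddle tangencies. As $\chi(P)=-1$, there is exactly one.
After a small perturbation it does not lie on $S$.

Orient the induced singular foliation of $P$ so that it enters along
$\lambda_1$ and $\lambda_2$ and leaves along $\lambda_3$. For $j=1,2$,
the compact $1$-manifold $S\cap P$ contains an arc $\alpha_j$ that
starts on $\lambda_j$, and this arc must end on $\lambda_3$. The
complement of these two arcs in $P$ is simply connected. A closed leaf
or a saddle loop would therefore bound a disc, and the disc would
contain a singularity of positive index. There is none. By the
Poincar\'e--Bendixson theorem, every leaf thus ends, in both
directions, on $\del P$ or at the saddle.

If no leaf starting on $\lambda_1$ reached the saddle, these leaves
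would sweep out an annulus from $\lambda_1$ onto all of $\lambda_3$.
This is prevented by $\alpha_2$. The same applies with the indices $1$
and $2$ exchanged. So one incoming separatrix starts on $\lambda_1$ and
the other on $\lambda_2$. The four separatrices form a tree $Y$, and
$P\setminus Y$ consists of two rectangles $R_1,R_2$, where $R_j$ is
foliated by arcs from $\lambda_j$ to $\lambda_3$.

Since $Y$ is a tree lying in a leaf, $\F$ is given near $Y$ by the
level sets of a submersion $f$, increasing along the co-orientation.
For $j=1,2$, choose a positive $1$-form on $\lambda_j$ with integral
$1$ that equals $df$ near the point $Y\cap\lambda_j$. Transport it
along the leaves of $\F$ to a neighbourhood of $R_j$. These two forms
and $df$ fit together to give a closed non-singular $1$-form $\theta$
that defines $\F$ near $P$. Its restriction $\eta$ to $P$ is standard.

Away from the saddle, there are vectors transverse to $P$ and positive
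for $\theta$ on both sides of $P$. At the saddle there are such vectors
on one side only. Using that side everywhere, and a partition of unity,
we get a vector field $Z$ near $P$ that is transverse to $P$, is
tangent to $\del X$, and satisfies $\theta(Z)=1$. The flow of $Z$
preserves $\theta$. In the collar given by this flow we have
$\theta=dt+\eta$.
\end{proof}

The three meridians all cross $P$ in the same direction, so the
following makes sense.

\begin{definition}
For each $n$, fix a foliation and a collar as in
Proposition~\ref{P:saddle}. The \emph{sign} $\epsilon(n)$ is $+1$ if
the meridians cross $P$ in the direction of increasing $t$, and $-1$
otherwise.
\end{definition}

The sign depends on the choices made, and we have no control over it.
As we shall see, none is needed.

\section{Existence of taut foliations}

We first show that, whatever its sign, the foliation associated to
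$u_n$ accounts for a whole half-line of surgeries.

\begin{proposition}\label{P:halfline}
If $\epsilon(n)(2N-n)\geq C_0(\beta+2)$, then $M_N$ has a taut
foliation.
\end{proposition}
\begin{proof}
Write $\epsilon=\epsilon(n)$ and $\ell=\epsilon(2N-n)$, and let $\F$ be
the chosen foliation.

Start at a point of $\lambda_i$ and follow its leaf in $T_i$, in the
direction of increasing $t$, until it returns to $\lambda_i$. Lift this
return map to an element $F_i\in G_i$ by the following rule: the path
along the leaf from $s$ to $F_i(s)$, followed by the path back to $s$
in the universal cover of $\lambda_i$, projects to a loop in the class
$\epsilon\mu_i$.

A closed leaf in $T_i$ has class $q\epsilon\mu_i+r\lambda_i$ with
$q>0$. It gives a point $s$ with $F_i^q(s)=s+ra_i$. As $u_n$ vanishes
on this class, \eqref{E:classes} shows that
$ra_i=-q\epsilon(b_i+n)$. So $F_i$ has translation number
$-\epsilon(b_i+n)$. An element of $G_i$ differs from the translation by
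its translation number by less than $\abs{a_i}\leq 2$. Hence
$$\Phi_i(s)=F_i^{-1}(s)-\epsilon n$$
defines an element of $G_i$ of displacement at most $\beta+2$.

By Proposition~\ref{P:block}, there is an admissible foliation of
$P\times[0,\ell]$ with transition $(\Phi_1,\Phi_2,\Phi_3)$. Cut $X$
along $P$ and insert this foliated piece. The result is again $X$, with
a new smooth foliation $\F'$.

A leaf in $T_i$ that enters the inserted piece at $s$ leaves it at
$\Phi_i(s)-\ell$. So the return map of $\F'$ is
$$s\longmapsto \Phi_i(F_i(s))-\ell=s-\epsilon n-\ell=s-2\epsilon N.$$
Since $a_i$ divides $2N$, every leaf of $\F'|_{T_i}$ closes up after
one return, in the class
$$\epsilon\bigl(\mu_i-(2N/a_i)\lambda_i\bigr).$$
These curves are the meridians of the filling that gives $M_N$. Capping
them with discs extends $\F'$ to a smooth foliation of $M_N$.

It remains to check tautness. A leaf that meets $\del X$ is crossed by
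the core of one of the filling solid tori. A leaf that misses $\del X$
also misses the inserted piece, by admissibility, and so is a leaf of
$\F$. It cannot be closed, because a closed leaf of the taut foliation
$\F$ would be a non-separating surface in the rational homology sphere
$M$. So it is non-compact, and meets a closed transversal.
\end{proof}

The theorems of the introduction can now be assembled.

\begin{proof}[Proof of Theorems~\ref{T:main}, \ref{T:contact}
and~\ref{T:pants}]
We begin with Theorem~\ref{T:pants}. Suppose that $N<N'$ and that
neither $M_N$ nor $M_{N'}$ has a taut foliation. Take $n=N+N'$, so that
$$2N'-n=n-2N=N'-N.$$
If $\epsilon(n)=+1$ we apply Proposition~\ref{P:halfline} to $N'$, and
if $\epsilon(n)=-1$ we apply it to $N$. In either case
$N'-N<C_0(\beta+2)$. So the theorem holds with $C=2C_0$.

We turn to Theorem~\ref{T:main}. Let $E_n$ be the event that $M(w_n)$
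has no taut foliation, and fix $\delta>0$. We use the notation of
Section~\ref{S:Heegaard}.

For $A>0$, let $U_A\subset\Lag\times\Lag$ be the open set of transverse
pairs for which $l$ has rank two, no $l_{ii}$ is an integer, and
$\beta<A$. By Theorem~\ref{T:matrices} and Fubini's theorem, proper
subvarieties of $\Lag\times\Lag$ are null for $\nu\times\check\nu$. By
Lemma~\ref{L:generic}, we can therefore choose $A$ with
$$(\nu\times\check\nu)(U_A)>1-\delta.$$
Next choose an integer $K$ with
$$\frac{C(1+A)+1}{K}<\delta.$$

As the support of $\rho$ generates $\Mod(\Sigma)$ as a semigroup, there
are $p,q\geq 1$ with $\rho^{*p}(1)>0$ and $\rho^{*q}(\tau)>0$. Then
$\rho^{*pq}$ gives positive mass to both $1$ and $\tau^p$. So, for
$m=Kpq$, the measure $\rho^{*m}$ gives positive mass to $\tau^{pj}$ for
each $j=1,\dots,K$. We can thus write
$$\rho^{*m}=\kappa\,\rho_1+(1-\kappa)\,\rho_0,$$
where $0<\kappa<1$, $\rho_1$ is the uniform measure on these $K$
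elements, and $\rho_0$ is a probability measure.

Choose $r$ disjoint blocks of $m$ consecutive steps in the middle third
of the word $w_n$, with $r\to\infty$ as $n\to\infty$. Generate the
product over the $k$th block as follows: toss a coin $\xi_k$, which
equals $1$ with probability $\kappa$ and $0$ otherwise, and then sample
from $\rho_{\xi_k}$. Doing this independently for each block does not
change the law of $w_n$. The sum $\Xi=\sum\xi_k$ has mean $r\kappa$ and
variance at most $r\kappa$. Hence
\begin{equation}\label{E:average}
\Bigl|\Prob(E_n)-\frac1r\sum_{k=1}^r\Prob(E_n\mid\xi_k=1)\Bigr|
=\Bigl|\mathbb{E}\Bigl[\mathbf{1}_{E_n}
\Bigl(1-\frac{\Xi}{r\kappa}\Bigr)\Bigr]\Bigr|
\leq\frac{1}{\sqrt{r\kappa}}.
\end{equation}

Now fix $k$ and condition on $\xi_k=1$. Then
$$w_n=\phi\,\tau^{pj}\,\psi,$$
where $\phi$, $j$ and $\psi$ are independent, $j$ is uniform on
$\{1,\dots,K\}$, and $\phi$ and $\psi$ are $\rho$-random walks whose
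lengths are at least $\lfloor n/3\rfloor$. The product $\phi\psi$ has
the law of $w_{n-m}$.

By Theorems~\ref{T:Maher} and~\ref{T:matrices}, for $n$ large and
uniformly in $k$, the following holds with probability at least
$1-2\delta$: the manifold $M(\phi\psi)$ is irreducible, and
$(\psi\Lambda,\phi^{-1}\Lambda')\in U_A$. When it holds, Lemmas
\ref{L:irred} and~\ref{L:generic} show that $P\subset M(\phi\psi)$
satisfies the hypotheses of Theorem~\ref{T:pants}, with $\beta<A$. By
that theorem and~\eqref{E:twist}, at most $C(1+A)+1$ of the $K$ values
of $j$ give a manifold without a taut foliation. So
$$\Prob(E_n\mid\xi_k=1)\leq 3\delta.$$
By~\eqref{E:average}, $\limsup\Prob(E_n)\leq 3\delta$. As $\delta$ was
arbitrary, Theorem~\ref{T:main} follows.

Finally, by Theorem~\ref{T:Maher}, the probability that $M(w_n)$ is
$S^1\times S^2$ tends to $0$. So Theorem~\ref{T:contact} follows from
Theorems~\ref{T:main} and~\ref{T:ET}.
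\end{proof}

\begin{remark}
Suppose that the manifold $M=M_0$ in Theorem~\ref{T:pants} has no taut
foliation, as happens when it is elliptic. Then the exceptional
interval contains $0$. So $M_N$ has a taut foliation whenever
$\abs{N}\geq C(1+\beta)$.
\end{remark}

\end{document}
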